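\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\supp}{\operatorname{supp}}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\title{Confinement of symmetric planar vortices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We bound the spreading of a nonnegative, compactly supported vorticity in a two-dimensional ideal fluid. The known bounds on the diameter of the support have exponent $1/4$ in time. We lower this exponent to $1/5$ for all data with $3$-fold rotational symmetry, and to $1/6$ for all data with $N$-fold symmetry, $N\ge4$. For arbitrary data we obtain $t^{1/4}$ with no logarithmic loss. The proof follows the angular momentum stored outside a circle whose radius is selected by a maximum principle.
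\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Planar flows tend to gather their vorticity into a few long-lived structures, often arranged with a rotational symmetry. The polygons of cyclones at the poles of Jupiter \cite{Adriani} and the vortex crystals of magnetized electron columns \cite{Fine} are two well-documented instances. Such structures shed thin filaments, and a filament of negligible circulation can remove a sizeable amount of angular momentum if it travels far enough. For this reason, the variational stability theorems for Kirchhoff ellipses and Kelvin waves in the whole plane require the support of the vorticity to remain in a given disc \cite{Tang,ChoiJeong}.

How far the filaments can go is the \emph{confinement problem}. For nonnegative vorticity, Marchioro \cite{Marchioro} proved in 1994 that the diameter of the support is $O(t^{1/3})$. Iftimie, Sideris and Gamblin \cite{ISG} improved this to $O((t\log t)^{1/4})$, and Serfati \cite{Serfati} reached the same exponent with an iterated logarithm; see the survey \cite{Iftimie}. To our knowledge the exponent $1/4$ has not been lowered since, in general or under any discrete rotational symmetry. In this paper we lower it under every rotational symmetry of order at least three, with no assumption of smallness, concentration or stability.

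\subsection{Mathematical setting}
The vorticity $\omega$ of an incompressible fluid with viscosity $\nu\ge0$ solves
\begin{equation}\label{eq:NS}
\partial_t\omega+u\cdot\nabla\omega=\nu\Delta\omega,\qquad
u(x,t)=\frac1{2\pi}\int_{\R^2}\frac{(x-y)^\perp}{|x-y|^2}\,\omega(y,t)\dd y,\qquad \omega|_{t=0}=\omega^{in}.
\end{equation}
We call $\omega^{in}$ \emph{admissible} if it is nonnegative, nonzero, compactly supported and satisfies $\int x\,\omega^{in}=0$. It is required to be a bounded function if $\nu=0$, and only a finite measure if $\nu>0$. It is \emph{$N$-fold symmetric} if it is invariant under the rotation of angle $2\pi/N$ about the origin, so that $N=1$ imposes nothing.

For admissible data, \eqref{eq:NS} has a unique global solution, by \cite{Yudovich} if $\nu=0$ and by \cite{GMO,GaGa} if $\nu>0$. This solution is nonnegative, is bounded for $t>0$, and keeps the symmetry of the data. If $\nu=0$ it is transported by the flow of $u$, and if $\nu>0$ it is smooth with Gaussian decay for $t>0$. Writing $\Gamma=\int\omega^{in}$ and $I=\int|x|^2\omega^{in}$, one has
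\begin{equation}\label{eq:cons}
\int\omega(x,t)\dd x=\Gamma,\qquad \int x\,\omega(x,t)\dd x=0,\qquad \int|x|^2\omega(x,t)\dd x=I+4\nu\Gamma t.
\end{equation}
The last quantity is the \emph{angular momentum}. The reference result is the following.

\begin{proposition}[\cite{ISG}]\label{prop:ISG}
Let $\nu=0$ and let $\omega^{in}$ be admissible. There is $C>0$ such that $\omega(t)$ is supported in $\{|x|\le C(t\log t)^{1/4}\}$ for all $t\ge2$.
\end{proposition}

The exponent $1/4$ has two independent causes. First, the quadrupole moment of the central part of the vorticity induces a radial velocity of size $I/R^3$ at distance $R$. Second, \eqref{eq:cons} allows a circulation of size $I/R^2$ to lie at distance $R$, and its self-induced velocity is again of size $I/R^3$. A symmetry of order $N\ge3$ removes the first cause. It has no effect on the second, since the distant vorticity may itself be symmetric.

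\subsection{Main result}

\begin{theorem}\label{th:main}
Let $\nu=0$ and let $\omega^{in}$ be admissible and $N$-fold symmetric. There is $C>0$ such that, for all $t\ge2$,
\[
\supp\omega(t)\subset\{|x|\le C\varrho_N(t)\},\qquad
\varrho_N(t):=\begin{cases}
t^{1/4}&\text{if }N=1,2,\\
t^{1/5}&\text{if }N=3,\\
t^{1/6}(\log t)^{3/2}&\text{if }N\ge4.
\end{cases}
\]
\end{theorem}

We deduce this from a scale-invariant estimate which also holds for viscous fluids. Set
\[
\cT_N(\eps):=\begin{cases}
\eps^{-1}&\text{if }N=1,2,\\
\eps^{-3/2}&\text{if }N=3,\\
\eps^{-2}|\log\eps|^{-9}&\text{if }N\ge4.
\end{cases}
\]

\begin{theorem}\label{th:quant}
Given integers $N,k\ge1$, there exist $c,\eps_0\in(0,1)$ with the following property. Let $\nu\ge0$ and let $\omega^{in}$ be admissible, $N$-fold symmetric and supported in $\{|x|\le R\}$. Assume that $\eps\in(0,\eps_0]$ and $T>0$ satisfy
\begin{equation}\label{eq:hyp}
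I+4\nu\Gamma T\le\eps\,\Gamma R^2,\qquad \Gamma T\le c\,R^2\,\cT_N(\eps).
\end{equation}
Then
\begin{equation}\label{eq:mass}
\int_{|x|\ge2R}\omega(x,t)\dd x\le\Gamma\eps^k\qquad\text{for all }t\in(0,T].
\end{equation}
If in addition $\nu=0$ and $R^2\|\omega^{in}\|_{L^\infty}\le\Gamma\eps^{4-k}$, then $\supp\omega(t)\subset\{|x|\le5R\}$ for all $t\in[0,T]$.
\end{theorem}

\begin{remark}[Concentrated data]
The bound \eqref{eq:mass} involves no Lebesgue norm of the vorticity other than $\Gamma$. For $\nu>0$ it therefore applies to any symmetric array of positive Dirac masses, stable or not. For $\nu=0$ and $N\ge4$, consider data of unit circulation, supported in $\{|x|\le d\}$ and bounded by a fixed power of $1/d$. Given $\beta\in(0,1)$, the choice $R=d^\beta$, $\eps=d^{2-2\beta}$ confines the support to $\{|x|\le5d^\beta\}$ for a time of order $d^{6\beta-4}|\log d|^{-9}$ as $d\to0$. The corresponding time without symmetry is $d^{4\beta-2}$.
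\end{remark}

\begin{remark}[What remains open]
We prove no lower bound, and we do not lower the exponent $1/4$ for data without symmetry. Heuristically, a central region whose $N$-th moment stays in phase with a distant particle pushes it outwards according to $r'\sim r^{-N-1}$, which gives $r\sim t^{1/(N+2)}$. Our exponents for $N=2,3,4$ match this rate, but we do not know whether a solution of \eqref{eq:NS} can realize it. For $N\ge5$ the proof stops at $1/6$ because of the cubic terms described next.
\end{remark}

\subsection{The role of differential rotation}
Choose units in which $R=1$ and the total mass of vorticity is one, so that the angular momentum is a small number $\eps$. The quantity
\[
\int(|x|^2-s)_+\,\omega\dd x
\]
changes only through the torque exerted across the circle $|x|^2=s$. This torque is quadratic in the vorticity lying near the circle, and estimating it directly gives the time scale $\eps^{-1}$. However, to leading order a particle at $x$ turns with angular speed $|x|^{-2}$, so two particles on opposite sides of the circle turn at different speeds. Their mutual torque is then the time derivative of their interaction energy divided by the difference of these speeds. The remainder is cubic, which suggests the time scale $\eps^{-2}$.

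The divisor is small when both particles are close to the circle. A lump of vorticity sitting on the circle ruins the estimate, and no circle fixed in advance is safe from such lumps. We therefore let the solution choose the circle. The integral above is convex in $s$, and its second derivative is the radial density of vorticity. Where it first touches a smooth barrier from below, this density is bounded at every scale. That is the only circle on which the time derivative has to be estimated. The main technical point is that the density bound survives the addition of the interaction energy, down to a scale $\ell$ of size about $\eps$. Below that scale the direct estimate of the torque is already sufficient.

Finally, the vorticity near the origin does not turn with angular speed $|x|^{-2}$. This is where the symmetry is used: it reduces the resulting error to $\eps^{N/2}$ for $N=3,4$.

\subsection{Relation to previous results}
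The pairing of rotational symmetry with angular momentum is suggested by the work of Dolce and Donati \cite{DD} on viscous vortex crystals. They show that, in the $N$-fold symmetric class, radial displacements can be controlled through the balance of angular momentum, with the radius of the configuration treated as a parameter to be chosen. We work with the angular momentum outside a circle. Our solutions are not close to any known state, and the radius of the circle is selected by a maximum principle.

Several other ingredients are classical. The symmetrization of the Biot--Savart kernel is used as in \cite{Schochet,ISG}, and the order of the argument, first the mass at large distance and then the trajectories, comes from \cite{Marchioro}. Removing a quadratic term by a quadratic correction is the normal form method \cite{Shatah}. Extracting second-order information at a contact point is the basic device of viscosity solutions \cite{CIL}. The idea that a differentially rotating disc exchanges angular momentum only at resonances is familiar in galactic dynamics \cite{LBK} and in the kinetic theory of point vortices \cite{DubinONeil,Chavanis}. We use no result from the physical literature.

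Confinement has also been studied in exterior domains \cite{ILL} and in a cylinder \cite{ChoiDenisov}. Much finer information is available for vorticity concentrated near point-vortex motions, both in ideal fluids \cite{BM,Zbarsky,Meyer} and in viscous ones \cite{DG,DD,DT}. These results rely on the concentration of the data, and they do not improve Proposition~\ref{prop:ISG} for general symmetric data.

\subsection{Plan of the paper}
In Section~\ref{sec:ref} we rescale the problem and estimate the deviation of the flow from pure differential rotation. The corrected angular momentum is introduced in Section~\ref{sec:func}, and the circle is selected in Section~\ref{sec:radius}. Section~\ref{sec:nonlin} proves both theorems for $N\ge3$, and Section~\ref{sec:nosym} treats $N=1,2$. An elementary kernel estimate is proved in Appendix~\ref{app}.

\section{Reformulation of the problem}\label{sec:ref}

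\subsection{Notations and conventions}
We identify $\R^2$ with $\mathbb C$ and write $\partial_{\theta_x}=x^\perp\cdot\nabla_x$. The integers $N,k$ are fixed, and $A\lesssim B$ means $A\le CB$ with $C$ depending only on them. The parameter $\eps$ is always small in terms of $N$ and $k$. Until Section~\ref{sec:nosym} we assume $N\ge3$. We set
\[
n:=\min(N,4),\qquad\Lambda:=\log(1/\eps),
\]
and we let $\ell$ be the integer power of $2$ such that
\begin{equation}\label{eq:ell}
\eps\Lambda^5\le\ell<2\eps\Lambda^5.
\end{equation}
The set of dyadic scales $\cD:=\{\ell,2\ell,4\ell,\dots,1\}$ has $O(\Lambda)$ elements.

\subsection{Symmetries and rescaled variables}
In the setting of Theorem~\ref{th:quant}, define
\[
\dd\mu_t(x):=\frac{R^2}{\Gamma}\,\omega\Big(Rx,\frac{2\pi R^2}{\Gamma}t\Big)\dd x,
\]
and rename $\Gamma T/(2\pi R^2)$ and $2\pi\nu/\Gamma$ as $T$ and $\nu$. By \eqref{eq:cons} and \eqref{eq:hyp}, the $\mu_t$ are $N$-fold symmetric probability measures, and
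\begin{equation}\label{eq:data}
\supp\mu_0\subset\{|x|\le1\},\qquad\int|x|^2\dd\mu_t\le\eps\ \text{ on }[0,T],\qquad\nu T\le\eps,\qquad T\le c\,\cT_N(\eps).
\end{equation}
We usually omit the index $t$. Let $K(x):=x^\perp/|x|^2$. If $f$ is smooth with bounded second derivatives, then $\int f\dd\mu_t$ is continuous on $[0,T]$ and of class $C^1$ on $(0,T]$, with
\begin{equation}\label{eq:weak}
\frac{\mathrm d}{\mathrm dt}\int f\dd\mu=\int|x|^{-2}\partial_{\theta_x}f\dd\mu+\cP(f)+\nu\int\Delta f\dd\mu,
\end{equation}
where
\[
\cP(f):=\iint\nabla f(x)\cdot\big(K(x-z)-K(x)\big)\dd\mu(x)\dd\mu(z).
\]
The first term in \eqref{eq:weak} is the differential rotation, and $\cP$ is the deviation from it. All these integrals converge absolutely, because $\mu_t$ has a bounded density for $t>0$.

\begin{lemma}\label{lem:split}
Let $\cN\subset\R^2\times\R^2$ be a Borel set that is invariant under $(x,z)\mapsto(z,x)$ and is defined by conditions on $|x|$ and $|z|$ only. Then
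\begin{equation}\label{eq:split}
|\cP(f)|\le\iint_{\cN}\Big(\frac{|\nabla f(x)-\nabla f(z)|}{|x-z|}+\frac{|\nabla f(x)|}{|x|}\Big)\dd\mu\dd\mu+\iint_{\cN^c}|\nabla f(x)|\,U(x,z)\dd\mu\dd\mu,
\end{equation}
where
\begin{equation}\label{eq:U}
U(x,z):=\frac{|z|^N}{|x|\,\big||x|^N-|z|^N\big|}\le\frac{|z|^2}{|x|\,\big||x|^2-|z|^2\big|}.
\end{equation}
\end{lemma}

\begin{proof}
On $\cN$ we exchange $x$ and $z$ and use that $K$ is odd. On $\cN^c$ we may replace $z$ by $e^{2\pi ij/N}z$ and average over $j$. Since $K(x)=i/\bar x$, it remains to observe that
\begin{equation}\label{eq:avg}
\frac1N\sum_{j=1}^N\frac1{x-e^{2\pi ij/N}z}-\frac1x=\frac{z^N}{x(x^N-z^N)}.
\end{equation}
The inequality in \eqref{eq:U} holds because $\tau^N/(1-\tau^N)$ and $1/(1-\tau^N)$ decrease with $N$ for $\tau\in(0,1)$.
\end{proof}

\subsection{Test functions near the origin and near a circle}

\begin{lemma}\label{lem:core}
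If $f$ is supported in $\{|x|\le3\}$ and $|\nabla^jf(x)|\le|x|^{N+2-j}$ for $j=1,2$, then $|\cP(f)|\lesssim\eps^{n/2}$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:split} with $\cN=\{1/2<|z|/|x|<2\}$, and put $r=\min(|x|,|z|)$. Both integrands in \eqref{eq:split} vanish unless $r\le3$. The first is $O(r^N)$ by the mean value theorem. We have $U\le2|z|^N|x|^{-N-1}$ if $|z|\le|x|/2$, and $U\le2/|x|$ if $|z|\ge2|x|$, so the second is $O(r^N)$ as well. For $r\le3$ we have $r^N\lesssim|x|^{n/2}|z|^{n/2}$. Since $n\le4$, Jensen's inequality gives
\[
|\cP(f)|\lesssim\Big(\int|x|^{n/2}\dd\mu\Big)^2\le\eps^{n/2}.\qedhere
\]
\end{proof}

Now fix $s\in[3,5]$. For $\delta\in\cD$ define the nested sets
\[
A_\delta:=\big\{\big||x|^2-s\big|\le\delta\big\}\quad\text{if }\delta\le\tfrac12,\qquad A_1:=\{|x|^2\ge s-1\},
\]
and let $m(\delta):=\mu(A_\delta)$. Note that $m(\delta)\le\eps$ by \eqref{eq:data}. All pair interactions will be compared with the symmetric kernel
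\[
q(x,z):=\frac{\min(1,|x|^2,|z|^2)}{\min\big(1,\max\big(\ell,\big||x|^2-|z|^2\big|\big)\big)}.
\]

\begin{lemma}\label{lem:q}
Let $\delta\in\cD$ with $\delta\le1/4$, and let $M\ge\eps$. Assume that $m(\delta')\le M\delta'$ for all $\delta'\in\cD$ with $\delta'\ge2\delta$. Then, for every $x\in A_\delta$,
\[
\int_{\R^2\setminus A_{2\delta}}q(x,z)\dd\mu(z)\lesssim M\Lambda,\qquad\int_{\R^2}q(x,z)\dd\mu(z)\lesssim M\Big(\Lambda+\frac\delta\ell\Big).
\]
\end{lemma}

\begin{proof}
If $z\notin A_{2\delta}$ then $\big||x|^2-|z|^2\big|\ge\frac12\big||z|^2-s\big|$. Hence $q\lesssim1/\delta'$ on $A_{\delta'}\setminus A_{\delta'/2}$ for each dyadic $\delta'\in[4\delta,1]$, and $q\lesssim|z|^2$ outside $A_1$. Each of these $O(\Lambda)$ regions contributes $O(M)$. On $A_{2\delta}$ we use $q\le1/\ell$.
\end{proof}

\begin{lemma}\label{lem:annulus}
Let $M\ge\eps$ and assume that $m(\delta')\le M\delta'$ for all $\delta'\in\cD$. Let $\delta\in\cD$, and let $f$ be supported in $A_\delta$ with $|\nabla^jf|\le\delta^{-j}$ for $j=1,2$. Then
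\[
|\cP(f)|\lesssim\frac{\mu(\supp f)}{\delta}\,M\Lambda.
\]
\end{lemma}

\begin{proof}
If $\delta\le1/4$, take $\cN=A_{2\delta}\times A_{2\delta}$ in Lemma~\ref{lem:split}. The first integral is $O(\delta^{-2}\mu(\supp f)\,m(2\delta))$. In the second one $x\in A_\delta$ and $z\notin A_{2\delta}$, so that $2\le|x|^2\le6$ and $\big||x|^2-|z|^2\big|\ge\ell$. There \eqref{eq:U} gives $U\lesssim q$, and Lemma~\ref{lem:q} applies.

If $\delta\ge1/2$, take $\cN=\{|x|\ge1,\ |z|\ge1\}$. The first integral is $O(\eps\,\mu(\supp f))$. In the second one $|x|^2\ge2$ and $|z|<1$, so $U\le|z|^2$ and the same bound holds.
\end{proof}

\section{The corrected angular momentum}\label{sec:func}

\subsection{Setting up the functional}
Let $G$ be the convolution of $\tau\mapsto\tau_+$ with $\ell^{-1}\phi(\cdot/\ell)$, where $\phi$ is a fixed smooth, even probability density supported in $[-1,1]$. Then
\begin{equation}\label{eq:G}
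\tau_+\le G(\tau)\le(\tau+\ell)_+,\qquad G(\tau)=\tau_+\ \text{ for }|\tau|\ge\ell,\qquad 0\le G'\le1,\qquad0\le G''\lesssim\ell^{-1}.
\end{equation}
For $s\in[3,5]$, the \emph{truncated angular momentum} is
\[
J(s,t):=\int G(|x|^2-s)\dd\mu_t(x).
\]
For $|y|<|x|$, the average of $\log|x-y|$ over the $N$ rotations of $y$ equals $\log|x|+\kappa(x,y)$, where
\[
\kappa(x,y):=\frac1N\log\big|1-(y/x)^N\big|.
\]
Differentiating in the angle, we find
\begin{equation}\label{eq:dkappa}
|\partial_{\theta_x}\kappa(x,y)|\le\frac{|y|^N}{|x|^N-|y|^N}\le\frac{|y|^2}{|x|^2-|y|^2}.
\end{equation}
We divide $\kappa$ by the difference of the angular speeds and set
\[
B(x,y):=\frac{2\kappa(x,y)}{|x|^{-2}-|y|^{-2}}=-\frac{2|y|^2\kappa(x,y)}{1-|y/x|^2}.
\]
This function is smooth on $\{|y|<|x|\}$ and invariant under simultaneous rotations of $x$ and $y$. Consequently
\begin{equation}\label{eq:homological}
\big(|x|^{-2}\partial_{\theta_x}+|y|^{-2}\partial_{\theta_y}\big)B=2\,\partial_{\theta_x}\kappa.
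\end{equation}
The next lemma is proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:B}
Let $|x|\ge1$, $|y|\le3$, $|y|<|x|$ and $D:=\min(1,|x|^2-|y|^2)$. For $j=0,1,2$,
\[
|\nabla_x^jB|\lesssim\frac{|y|^{N+2}}{D^{1+j}}\log\frac2D,\qquad|\nabla_y^jB|\lesssim\frac{|y|^{N+2-j}}{D^{1+j}}\log\frac2D.
\]
\end{lemma}

Fix a smooth nondecreasing function $\chi$ equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Define
\[
\chi_s^+(x):=\chi\Big(\frac{|x|^2-s}{\ell}\Big),\qquad\chi_s^-(y):=\chi\Big(\frac{s-|y|^2}{\ell}\Big),\qquad b_s(x,y):=\chi_s^+(x)\chi_s^-(y)B(x,y).
\]
Extended by zero, $b_s$ is smooth on $\R^2\times\R^2$ with bounded derivatives. The \emph{corrected angular momentum} is
\[
E(s,t):=J(s,t)+W(s,t),\qquad W(s,t):=\iint b_s(x,y)\dd\mu_t(x)\dd\mu_t(y).
\]
It is continuous on $[3,5]\times[0,T]$ and vanishes at $t=0$.

On the support of $b_s$ we have $|x|^2-|y|^2\ge2\ell$ and $|y|^2\le5$. Lemma~\ref{lem:B} and \eqref{eq:ell} therefore give
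\begin{equation}\label{eq:bW}
|b_s|\lesssim\Lambda q,\qquad|W(s,t)|\lesssim\frac{\Lambda\eps}{\ell}\,\mu_t(|x|^2\ge s)\le\Lambda^{-4}\mu_t(|x|^2\ge s).
\end{equation}
Together with \eqref{eq:G} and \eqref{eq:data}, this shows that
\begin{equation}\label{eq:trivial}
0\le J\le\eps,\qquad|E|\le2\eps.
\end{equation}

\subsection{The evolution identity}

\begin{lemma}\label{lem:identity}
For $s\in[3,5]$ and $t\in(0,T]$ one has $\partial_tE=\mathrm Q+\mathrm C+\mathrm V$, with the following three terms.
\begin{itemize}
\item The quadratic term is
\[
\mathrm Q:=-2\iint_{|y|<|x|}a_s(x,y)\,\partial_{\theta_x}\kappa(x,y)\dd\mu\dd\mu,
\]
where $a_s(x,y):=G'(|x|^2-s)-G'(|y|^2-s)-\chi_s^+(x)\chi_s^-(y)$.
\item The cubic term is
\[
\mathrm C:=\int\cP\big(b_s(\cdot,y)\big)\dd\mu(y)+\int\cP\big(b_s(x,\cdot)\big)\dd\mu(x).
\]
\item The viscous term is
\[
\mathrm V:=\nu\int\Delta\big(G(|x|^2-s)\big)\dd\mu+\nu\iint(\Delta_x+\Delta_y)b_s\dd\mu\dd\mu.
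\]
\end{itemize}
\end{lemma}

\begin{proof}
The function $x\cdot K(x-y)=-\partial_{\theta_x}\log|x-y|$ changes sign when $x$ and $y$ are exchanged. The inviscid part of $\partial_tJ$ is thus
\[
2\iint G'(|x|^2-s)\,x\cdot K(x-y)\dd\mu\dd\mu=-2\iint_{|y|<|x|}\big(G'(|x|^2-s)-G'(|y|^2-s)\big)\partial_{\theta_x}\kappa\dd\mu\dd\mu,
\]
where we also averaged over the $N$ rotations of $y$. To differentiate $W$, we apply \eqref{eq:weak} in each variable. The cutoffs are radial, so by \eqref{eq:homological} the two rotation terms add up to $2\iint\chi_s^+\chi_s^-\,\partial_{\theta_x}\kappa\dd\mu\dd\mu$. The remaining terms are $\mathrm C$ and $\mathrm V$.
\end{proof}

\section{Choice of the radius}\label{sec:radius}

\subsection{The barrier}
Define
\[
p:=4(k+2)\Lambda,\qquad\Phi(s,t):=\eps^{k+2-t/T}\cosh\big(p(s-4)\big).
\]
We will use that
\begin{equation}\label{eq:Phi}
\partial_t\Phi=\frac\Lambda T\Phi,\qquad\Phi(s',t)\le e^{p|s-s'|}\Phi(s,t),\qquad\Phi(s,t)\ge\tfrac12\ \text{ if }|s-4|\ge\tfrac14.
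\end{equation}
The time is fixed throughout this section, and we drop it from the notation.

\begin{lemma}\label{lem:tail}
Assume that $E\le\Phi$ on $[3,5]$. Then, for $|s-4|\le1/2$,
\begin{equation}\label{eq:tail}
\mu\big(|x|^2\ge s-1/p\big)\le15\,p\,\Phi(s).
\end{equation}
\end{lemma}

\begin{proof}
Let $Y:=\max_{[3,5]}J/\Phi$. For $|s-4|\le1/2$, \eqref{eq:G} and \eqref{eq:Phi} give
\begin{equation}\label{eq:tailY}
\mu\big(|x|^2\ge s-1/p\big)\le pJ(s-2/p)\le e^2pY\Phi(s).
\end{equation}
By \eqref{eq:bW} it follows that $|W(s)|\le\frac12Y\Phi(s)$, and hence $J(s)\le(1+Y/2)\Phi(s)$. For the other values of $s$ we have $J/\Phi\le2\eps$. Thus $Y\le1+Y/2$, that is $Y\le2$, and \eqref{eq:tailY} yields the claim.
\end{proof}

\subsection{The vorticity near a contact point}
We say that $s\in[3,5]$ is a \emph{contact point} if $E\le\Phi$ on $[3,5]$ and $E(s)=\Phi(s)$. We then write $\Phi_*:=\Phi(s)$. By \eqref{eq:trivial} and \eqref{eq:Phi},
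\[
|s-4|<\tfrac14,\qquad\Phi_*\le2\eps.
\]
The following proposition is the heart of the argument.

\begin{proposition}\label{prop:density}
Let $s$ be a contact point. There are numbers $M$ and $M_+$ with $\eps\le M\lesssim\Lambda^2\eps$ and $M_+\lesssim\Lambda^2\Phi_*$ such that, for all $\delta\in\cD$,
\begin{equation}\label{eq:density}
m(\delta)\le M\delta,\qquad\mu\big(A_\delta\cap\{|x|^2\ge s-2\ell\}\big)\le M_+\delta.
\end{equation}
\end{proposition}

\begin{proof}
We claim that
\begin{equation}\label{eq:claim}
m(\delta)\le500\,p^2\Phi_*\delta\qquad\text{for all }\delta\in\cD\text{ with }2\ell\le\delta\le1/p.
\end{equation}
The claim implies the proposition. Indeed, $m(\ell)\le m(2\ell)$, and for $\delta>1/p$ we have $m(\delta)\le\eps\le p\eps\delta$, while the second bound in \eqref{eq:density} follows from \eqref{eq:tail}.

We prove \eqref{eq:claim} by descending induction on $\delta$. For $1/(32p)\le\delta\le1/p$ it follows from \eqref{eq:tail}. Now let $\delta\in\cD$ with $4\ell\le\delta<1/(16p)$, and assume \eqref{eq:claim} at all scales in $\cD\cap[\delta,1/p]$. In particular,
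\begin{equation}\label{eq:induct}
m(\delta')\le1000\,p^2\eps\,\delta'\qquad\text{for all }\delta'\in\cD\text{ with }\delta'\ge\delta.
\end{equation}
We must prove \eqref{eq:claim} at scale $\delta/2$. For a function $F$ of $s$, write
\[
[F]:=F(s+\delta)+F(s-\delta)-2F(s).
\]
Since $s$ is a contact point and $p\delta\le1$,
\begin{equation}\label{eq:second}
[J]+[W]\le[\Phi]=2\big(\cosh(p\delta)-1\big)\Phi_*\le2p^2\delta^2\Phi_*.
\end{equation}

The second difference of $\tau\mapsto\tau_+$ is the tent function $(\delta-|\tau|)_+$. After mollification at scale $\ell\le\delta/4$, it is nonnegative everywhere and at least $\delta/4$ on $\{|\tau|\le\delta/2\}$. Hence
\begin{equation}\label{eq:convex}
[J]\ge\frac\delta4\,m(\delta/2).
\end{equation}

Next, the kernel $B$ does not depend on $s$. The differences $b_{s\pm\delta}-b_s$ therefore vanish unless $x$ or $y$ belongs to $A_{4\delta}$, and they are $O(\Lambda q)$ by \eqref{eq:bW}. We apply Lemma~\ref{lem:q} at scale $4\delta$, which is allowed by \eqref{eq:induct}, and we bound $m(4\delta)$ by the induction hypothesis. This gives
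\[
|[W]|\lesssim\Lambda\,m(4\delta)\,p^2\eps\Big(\Lambda+\frac\delta\ell\Big)\lesssim p^2\delta^2\Phi_*\,\frac{\Lambda^2p^2\eps}{\ell}\lesssim\frac{p^2\delta^2\Phi_*}{\Lambda},
\]
with constants independent of $\delta$. For $\eps$ small we conclude that $|[W]|\le p^2\delta^2\Phi_*$. Then \eqref{eq:second} and \eqref{eq:convex} yield $m(\delta/2)\le12\,p^2\Phi_*\delta$, which closes the induction.
\end{proof}

\section{The nonlinear estimates}\label{sec:nonlin}

\subsection{The rate of change at a contact point}

\begin{proposition}\label{prop:rate}
If $s$ is a contact point at a time $t\in(0,T]$, then
\[
|\mathrm Q|+|\mathrm C|+|\mathrm V|\lesssim\big(\Lambda^{10}\eps^2+\Lambda\eps^{n/2}+\Lambda^2\nu\big)\Phi_*.
\]
\end{proposition}

We first explain how this gives the bound on the mass.

\begin{proof}[Proof of \eqref{eq:mass} for $N\ge3$]
At $t=0$ we have $E=0<\Phi$ on $[3,5]$. Suppose that $E<\Phi$ fails somewhere in $[3,5]\times[0,T]$. By continuity there is a first such time $t\in(0,T]$, and at that time there is a contact point $s$ with
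\[
\partial_tE(s,t)\ge\partial_t\Phi(s,t)=\Lambda\Phi_*/T.
\]
Lemma~\ref{lem:identity}, Proposition~\ref{prop:rate} and \eqref{eq:data} then give
\[
1\lesssim\Lambda^9\eps^2T+\eps^{n/2}T+\Lambda\nu T\lesssim c+\Lambda\eps.
\]
This is false if $c$ and $\eps_0$ are small enough. Hence $E<\Phi$ throughout, and Lemma~\ref{lem:tail} with $s=4$ shows that
\begin{equation}\label{eq:mumass}
\mu_t(|x|\ge2)\le15\,p\,\eps^{k+1}\le\eps^k\qquad\text{for all }t\in[0,T].\qedhere
\end{equation}
\end{proof}

The proof of Proposition~\ref{prop:rate} takes three steps, in which $M$ and $M_+$ are given by Proposition~\ref{prop:density}.

\subsubsection*{\textbf{Step 1: the quadratic term}}
Let $|y|<|x|$, and suppose that neither point lies in $A_{2\ell}$. If the two points are on the same side of the circle $|x|^2=s$, then $G'$ takes the same value at both and $\chi_s^+\chi_s^-=0$. If they are on opposite sides, then the difference of the values of $G'$ and the product $\chi_s^+\chi_s^-$ both equal $1$. Thus $a_s$ vanishes unless $x$ or $y$ lies in $A_{2\ell}$.

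Moreover, \eqref{eq:G} and the support of $\chi_s^+\chi_s^-$ imply
\[
|a_s(x,y)|\lesssim\min\Big(1,\frac{|x|^2-|y|^2}{\ell}\Big).
\]
Since $|y|^2\le6$ wherever $a_s\ne0$, \eqref{eq:dkappa} gives $|a_s\,\partial_{\theta_x}\kappa|\lesssim q$. By Lemma~\ref{lem:q} and \eqref{eq:density},
\[
|\mathrm Q|\lesssim m(2\ell)\,M\Lambda\lesssim M_+\ell\,M\Lambda\lesssim\Lambda^{10}\eps^2\Phi_*.
\]

\subsubsection*{\textbf{Step 2: the cubic term}}
For $\delta\in\cD$ with $4\ell\le\delta\le1/2$, put $\eta_\delta(\tau):=\chi(4\tau/\delta)-\chi(2\tau/\delta)$, and put $\eta_1(\tau):=\chi(4\tau)$. These functions add up to $\chi(\tau/\ell)$. The support of $\eta_\delta$ lies in $[\delta/4,\delta]$ if $\delta<1$, and in $[1/4,\infty)$ if $\delta=1$. Thus $b_s$ is the sum of the $O(\Lambda^2)$ pieces
\[
b_{\delta,\delta'}(x,y):=\eta_\delta(|x|^2-s)\,\eta_{\delta'}(s-|y|^2)\,B(x,y).
\]
The piece $b_{\delta,\delta'}$ is supported in $X_\delta\times Y_{\delta'}$, where
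\[
X_\delta:=A_\delta\cap\{|x|^2\ge s\},\qquad Y_{\delta'}:=A_{\delta'}\ \text{ if }\delta'<1,\qquad Y_1:=\{|y|^2\le s-\tfrac14\}.
\]
By \eqref{eq:density} and \eqref{eq:data},
\begin{equation}\label{eq:XY}
\mu(X_\delta)\le M_+\delta,\qquad\int_{Y_{\delta'}}|y|^2\dd\mu\lesssim M\delta'.
\end{equation}
On the support of $b_{\delta,\delta'}$ we have $D\ge(\delta+\delta')/4$. Lemma~\ref{lem:B} therefore gives, for $j=1,2$,
\beg{equation}\label{eq:pieces}
|\nabla_x^jb_{\delta,\delta'}|\lesssim\frac{\Lambda|y|^2}{(\delta+\delta')\,\delta^j},\qquad|\nabla_y^jb_{\delta,\delta'}|\lesssim\frac{\Lambda|y|^2}{(\delta+\delta')\,(\delta')^j}.
\end{equation}
We apply Lemma~\ref{lem:annulus} in the variable $x$ and then integrate in $y$ using \eqref{eq:XY}. This yields
\[
\int\big|\cP\big(b_{\delta,\delta'}(\cdot,y)\big)\big|\dd\mu(y)\lesssim\frac{\Lambda}{\delta+\delta'}\,M\delta'\cdot M_+\cdot M\Lambda\le\Lambda^2M_+M^2.
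\]
When $\delta'<1$ we can also apply Lemma~\ref{lem:annulus} in the variable $y$, which gives
\[
\int\big|\cP\big(b_{\delta,\delta'}(x,\cdot)\big)\big|\dd\mu(x)\lesssim\frac{\Lambda}{\delta+\delta'}\,M_+\delta\cdot M\cdot M\Lambda\le\Lambda^2M_+M^2.
\]
The total contribution of these terms is $O(\Lambda^4M_+M^2)=O(\Lambda^{10}\eps^2\Phi_*)$.

It remains to treat the action of $\cP$ in the variable $y$ when $\delta'=1$. We sum these pieces over $\delta$ and obtain
\[
f_x(y):=\chi_s^+(x)\,\eta_1(s-|y|^2)\,B(x,y).
\]
On the support of this function $D\ge1/4$, and the derivatives of the cutoff in $y$ vanish for $|y|\le1$. By Lemma~\ref{lem:B}, $f_x$ satisfies the hypotheses of Lemma~\ref{lem:core} up to a constant factor, uniformly in $x$. Using \eqref{eq:tail}, we find
\[
\int|\cP(f_x)|\dd\mu(x)\lesssim\eps^{n/2}\mu(|x|^2\ge s)\lesssim\Lambda\eps^{n/2}\Phi_*.
\]

\subsubsection*{\textbf{Step 3: the viscous term}}
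We have $\Delta(G(|x|^2-s))=4G'+4|x|^2G''$. By \eqref{eq:G}, \eqref{eq:tail} and \eqref{eq:density}, the integral of this function is at most a constant times
\[
\mu(|x|^2\ge s-\ell)+m(\ell)/\ell\lesssim\Lambda^2\Phi_*.
\]
By \eqref{eq:XY} and \eqref{eq:pieces}, each piece of $b_s$ satisfies
\[
\iint|(\Delta_x+\Delta_y)b_{\delta,\delta'}|\dd\mu\dd\mu\lesssim\frac{\Lambda\,M_+\delta\,M\delta'}{(\delta+\delta')\min(\delta,\delta')^2}\le\frac{\Lambda M_+M}{\ell}\lesssim\Phi_*.
\]
Summing over the $O(\Lambda^2)$ pieces gives $|\mathrm V|\lesssim\Lambda^2\nu\,\Phi_*$. This completes the proof of Proposition~\ref{prop:rate}.\qed

\subsection{From the mass to the support}\label{sec:support}
The radial velocity of a distant particle can be as large as $\eps$, so we need the correction $B$ once more, now along a single trajectory.

\begin{proof}[End of the proof of Theorem~\ref{th:quant} for $N\ge3$]
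Let $\nu=0$. The additional hypothesis says that the density of $\mu_t$ is bounded by $\eps^{4-k}$. The support of $\mu_t$ is transported by the velocity $v:=K*\mu_t$. Fix a smooth radial function $\vartheta$ with values in $[0,1]$, equal to $1$ on $\{|y|\le2\}$ and to $0$ on $\{|y|\ge3\}$. The classical inequality
\[
\|K*f\|_{L^\infty}\lesssim\|f\|_{L^1}^{1/2}\|f\|_{L^\infty}^{1/2}
\]
and \eqref{eq:mumass} show that $(1-\vartheta)\mu_t$ induces a velocity of size $O(\eps^2)$. For $4\le|x|\le5$, averaging over rotations as in \eqref{eq:avg} then gives
\begin{equation}\label{eq:v}
v(x)=K(x)+O(\eps),\qquad2x\cdot v(x)=-2\int\vartheta(y)\,\partial_{\theta_x}\kappa(x,y)\dd\mu(y)+O(\eps^2).
\end{equation}
In the same annulus define
\[
Z(x,t):=\int\vartheta(y)B(x,y)\dd\mu_t(y).
\]
By Lemma~\ref{lem:B} we have $|Z|+|\nabla Z|\lesssim\eps$, and $\vartheta B(x,\cdot)$ satisfies the hypotheses of Lemma~\ref{lem:core} up to a constant factor. Combining \eqref{eq:weak}, \eqref{eq:homological} and the first relation in \eqref{eq:v}, we obtain
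\[
(\partial_t+v\cdot\nabla)Z=2\int\vartheta(y)\,\partial_{\theta_x}\kappa(x,y)\dd\mu(y)+O(\eps^{n/2}+\eps^2).
\]
Along any trajectory $X(t)$, and as long as $4\le|X|\le5$, the second relation in \eqref{eq:v} therefore yields
\[
\Big|\frac{\mathrm d}{\mathrm dt}\big(|X|^2+Z(X,t)\big)\Big|\lesssim\eps^{n/2}.
\]
If a trajectory crossed this annulus before time $T$, we would get $9\lesssim\eps+\eps^{n/2}T\le\eps+c$. This is impossible for $c$ and $\eps_0$ small. Since $\supp\mu_0\subset\{|x|\le1\}$, the support stays in $\{|x|\le5\}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
We return to the original variables. Given $t\ge2$, apply Theorem~\ref{th:quant} with
\[
k=6,\qquad T=t,\qquad R=A\varrho_N(t),\qquad\eps=\frac{I}{\Gamma R^2}.
\]
(For $N=1,2$ that theorem is proved in the next section.) If $A$ is large in terms of $\omega^{in}$, then $\supp\omega^{in}\subset\{|x|\le R\}$, $\eps\le\eps_0$ and $R^2\|\omega^{in}\|_{L^\infty}\le\Gamma\eps^{-2}$, for every $t\ge2$. Up to constants depending on $\Gamma$ and $I$, the quantity $R^2\cT_N(\eps)$ is at least $A^4t$ for $N=1,2$, at least $A^5t$ for $N=3$, and at least $A^6(\log A)^{-9}t$ for $N\ge4$. Hence \eqref{eq:hyp} holds for $A$ large, independently of $t$.
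\end{proof}

\section{Data without symmetry}\label{sec:nosym}

It remains to prove Theorem~\ref{th:quant} for $N=1$, which contains the case $N=2$. We use the definitions of $U$, $\kappa$ and $B$ with $N=1$, and we have $T\le c/\eps$. The bound \eqref{eq:split}, the identity \eqref{eq:homological} and Lemmas~\ref{lem:q} and~\ref{lem:B} remain valid. The symmetry is replaced by the identity $\int y\dd\mu=0$, and the region near the origin is left out of the correction.

Let $\vartheta_0$ be a smooth radial cutoff with values in $[0,1]$, equal to $1$ on $\{|y|\le1/2\}$ and to $0$ on $\{|y|\ge1\}$. We replace $b_s$ by $(1-\vartheta_0(y))\,b_s$. On the new support $|y|\ge1/2$, so \eqref{eq:bW} and \eqref{eq:pieces} still hold. Section~\ref{sec:radius} and Step~3 are therefore unchanged. There are three modifications in the rest of the argument.

First, the inequalities in \eqref{eq:U} and \eqref{eq:dkappa} are weaker near the origin. In the proofs of Lemma~\ref{lem:annulus} and of Step~1, the bounds $U\lesssim q$, $U\le|z|^2$ and $|a_s\partial_{\theta_x}\kappa|\lesssim q$ become
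\[
U\lesssim q+\min(1,|z|),\qquad U\lesssim|z|,\qquad|a_s\partial_{\theta_x}\kappa|\lesssim q+\min(1,|y|).
\]
Since $\int|z|\dd\mu\le\eps^{1/2}$, the factor $M\Lambda$ in both places is replaced by $M\Lambda+\eps^{1/2}\lesssim\eps^{1/2}$. The term $\mathrm Q$ and the dyadic terms of Step~2 then contribute
\[
O\big(M_+\ell\,\eps^{1/2}+\Lambda^3M_+M\eps^{1/2}\big)=O(\Lambda^7\eps^{3/2}\Phi_*).
\]

Second, the function $f_x$ of Step~2 is now supported in $\{1/2\le|y|\le3\}$, and its derivatives of order at most two are $O(1)$. Taking $\cN=\R^2\times\R^2$ in \eqref{eq:split} gives $|\cP(f_x)|\lesssim\mu(|y|\ge1/2)\lesssim\eps$. By \eqref{eq:tail}, this term contributes $O(\Lambda\eps\Phi_*)$.

Third, the identity of Lemma~\ref{lem:identity} acquires the additional term
\begin{equation}\label{eq:extra}
-2\iint\chi_s^+(x)\,\vartheta_0(y)\,\partial_{\theta_x}\kappa(x,y)\dd\mu\dd\mu.
\end{equation}
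On its support $\partial_{\theta_x}\kappa=-\operatorname{Im}(y/x)+O(|y|^2)$, while
\[
\Big|\int\vartheta_0(y)\,y\dd\mu\Big|=\Big|\int(1-\vartheta_0(y))\,y\dd\mu\Big|\le2\eps.
\]
Thus \eqref{eq:extra} is $O(\eps\,\mu(|x|^2\ge s))=O(\Lambda\eps\Phi_*)$.

Altogether, $|\partial_tE|\lesssim(\Lambda\eps+\Lambda^2\nu)\Phi_*$ at a contact point. Since $T\le c/\eps$, the bound \eqref{eq:mumass} follows as before.

Finally, let $\nu=0$. The second relation in \eqref{eq:v} is still valid. The computation used for \eqref{eq:extra}, with $\vartheta$ in place of $\vartheta_0$, shows that $|x\cdot v(x)|\lesssim\eps$ for $4\le|x|\le5$. Hence no trajectory crosses this annulus before time $c/\eps$ when $c$ is small. The proof of Theorem~\ref{th:quant} is complete.\qed

\appendix

\section{Bounds on the interaction kernel}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:B}]
The proof works for every $N\ge1$. Write $B(x,y)=|y|^2h(\zeta)$, where $\zeta=y/x$ and
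\[
h(\zeta):=-\frac2N\,\frac{\log|1-\zeta^N|}{1-|\zeta|^2}.
\]
The function $h$ is real analytic in the unit disc and vanishes to order $N$ at the origin. Since $|1-\zeta^N|\ge1-|\zeta|$, we have
\[
|\nabla^jh(\zeta)|\lesssim\frac{|\zeta|^{N-j}}{(1-|\zeta|)^{1+j}}\log\frac2{1-|\zeta|},\qquad j=0,1,2.
\]
Moreover $1-|\zeta|\gtrsim D$, because $|y|\le3$ and
\[
1-|\zeta|^2=\frac{|x|^2-|y|^2}{(|x|^2-|y|^2)+|y|^2}\ge\frac D{10}.
\]
The map $\zeta$ is linear in $y$, with derivative of size $1/|x|$, and its derivatives of order $j$ in $x$ are $O(|\zeta||x|^{-j})$. The chain rule now gives both estimates with an extra factor $|x|^{-N}\le1$.
\end{proof}

\end{document}
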